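\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\disk{\mathbb{D}}
\def\d{\partial}
\def\ol{\overline}
\def\Ac{\mathcal{A}} \def\Bc{\mathcal{B}}
\def\Nc{\mathcal{N}} \def\Uc{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\f}[1]{f^{\circ #1}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Loops, returns and locally connected Julia sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the slices $Per_k(0)$, $k\ge 2$, of quadratic rational functions, we prove
that all functions in the bifurcation locus have locally connected Julia sets,
except possibly those with Siegel disks and those on the boundaries of the
finitely many type B components.
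Cremer points and infinite renormalization are allowed.
\end{abstract}

\maketitle

\section{Introduction}

Laminations, matings and captures provide topological models for Julia sets.
All these models are locally connected.
Thus, before we can hope to model the functions in a given family,
we need to know which of them have locally connected Julia sets.
For quadratic polynomials with connected Julia sets, the answer is delicate.
By a theorem of Yoccoz, local connectivity holds if all cycles are repelling and the
polynomial is at most finitely renormalizable.
It fails if there is a Cremer point, and it fails for some infinitely
renormalizable polynomials; see \cite{Milnor-LC}.

Quadratic polynomials form the first member of a sequence of parameter
slices introduced by M. Rees \cite{Rees} and J. Milnor \cite{Milnor}.
A point of the slice $Per_k(0)$ is a conformal conjugacy class of quadratic rational
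functions with marked critical points $c_1$, $c_2$ such that $c_1$ has exact
period $k$.
Let $\Bc\subset Per_k(0)$ be the set where $c_2$ lies in the immediate basin of the
cycle of $c_1$.
For $k\ge 2$, this is a finite union of hyperbolic components, those of {\em type B}.
We write $\Uc_k$ for the union of all components of $Per_k(0)-\ol\Bc$ that contain a
hyperbolic element.
The open set $\Uc_k$ contains the entire bifurcation locus off $\d\Bc$.
If hyperbolic elements are dense in the slice, then $\Uc_k=Per_k(0)-\ol\Bc$.

In this paper, we prove that, {\em for every $k\ge 2$, every function in $\Uc_k$
without Siegel disks has locally connected Julia set.}
Nothing is assumed about the orbit of $c_2$.
It may be dense in the Julia set, the function may be infinitely renormalizable
with any combinatorics, and it may have a Cremer point.
As a consequence, we identify Julia sets with the Sierpi\'nski carpet in entire
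regions of the slices.
The main results are Theorems \ref{t:inradius}, \ref{t:null} and \ref{t:main},
and Corollary \ref{c:carpet}.

For general $k$, local connectivity was known under restrictions on the critical
orbit, e.g. for geometrically finite functions \cite{TY}.
Timorin \cite{T09} and Mashanova--Timorin \cite{MT} described the functions on
the boundaries of type C components outside $\ol\Bc$; there, $c_2$ is not recurrent.
Recurrent critical points are usually handled with a {\em puzzle}, i.e. with an
invariant graph and its preimages.
Puzzles in $Per_2(0)$ are used in \cite{AY,Dudko,T08}, and Rees has studied Markov
partitions that persist near the closure of a hyperbolic component \cite{Rees16}.
Roesch \cite{Roesch} built puzzles for cubic Newton maps and discovered that a
locally connected Julia set can contain a small Julia set that is not locally
connected.
We do not know of a puzzle construction that covers $\Uc_k$ for $k\ge 3$,
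and we will not need one.
Instead, we use two tools from planar probability: Werner's
conformally invariant measure on loops \cite{Werner}, and a counting lemma of
Benjamini and Schramm \cite{BS}.

\paragraph{\em Organization of the paper}
The main task is to show that the diameters of Fatou components tend to zero,
even if the orbit of $c_2$ accumulates on the boundary of the immediate basin.
In Section 2, we use the loop measure to obtain a dichotomy: either pullbacks
of certain small disks around $c_2$ are well separated, or $c_2$ returns with
bounded geometry at every scale.
In Section 3, we assume the second alternative and estimate the disks inscribed in
Fatou components.
In Section 4, we estimate diameters under both alternatives.
Section 5 returns to the parameter slices.

\section{Pullbacks, loops and returns}
In Sections 2--4, we fix a quadratic rational function $f$ such that one critical
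point is periodic and the other belongs to the Julia set $J$.
In this section, we study how small disks around the second critical point pull back.

\subsection{Pullbacks}
\label{ss:pull}
Put the periodic critical point at $\infty$ and the other one at $0$.
Then $f(-z)=f(z)$.
Set $v=f(0)$ and $v_i=\f{i}(v)$.
The only preimage of $v$ is $0$, and $|f(z)-v|$ is comparable to $|z|^2$ near $0$.
Let $\Ac$ be the immediate basin of the cycle of $\infty$.
Remove from the sphere a forward invariant open neighborhood of this cycle that is
compactly contained in $\Ac$.
What remains is a compact set $K\subset\C$ with $f^{-1}(K)\subset K$.
There is $r_0>0$ such that $B(z,r_0)\subset K$ for all $z\notin\Ac$, where $B(z,r)$
is the Euclidean disk.
The letters $C$ and $c$ denote positive constants that depend only on $f$ and
may change from one occurrence to the next.

Let $\Delta\subset K$ be a topological disk.
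A {\em pullback} of $\Delta$ of {\em order} $n\ge 0$ is a component $W$ of the
preimage of $\Delta$ under $\f n$.
Since $v$ is the only critical value in $K$, every pullback is a topological disk
in $K$.
The {\em degree} of $W$ is the degree of $\f n:W\to\Delta$.
It gains a factor of 2 for each $i<n$ with $0\in\f i(W)$, and every such $i$ gives
a point $v_{n-i-1}\in\Delta$.
Pullbacks of degree one are called {\em univalent}.
A univalent pullback containing $v$ is called a {\em source} of $\Delta$.
Thus, in any chain of successive pullbacks, the first one that contains $v$ is
a source.

We say that the pullbacks of $\Delta$ {\em shrink} if their diameters tend to zero
uniformly as the order tends to infinity.
We will use the Koebe theorems and the following two facts.
The first is the {\em shrinking lemma} \cite{LM}: if $\Delta$ meets $J$ and
$\Delta'\Subset\Delta$, then those pullbacks of $\Delta'$ that lie in pullbacks of
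$\Delta$ of a given bounded degree shrink.
The second is {\em Ma\~n\'e's theorem} \cite{Mane}: if $0$ is not recurrent, then
every point of $J$ has a neighborhood, whose pullbacks shrink (note that $f$ has
no parabolic cycles).

\subsection{The loop measure}
Werner \cite{Werner} constructed a measure on simple closed curves in the plane,
namely, the measure on outer boundaries of Brownian loops.
We regard it as a measure $\nu$ on bounded Jordan domains $\gamma$.
It has the following properties.
\begin{enumerate}
\item[(W1)] A conformal isomorphism $\Omega\to\Omega'$ of simply connected plane
domains takes the restriction of $\nu$ to $\{\gamma\Subset\Omega\}$ to the
restriction of $\nu$ to $\{\gamma\Subset\Omega'\}$.
\item[(W2)] We have $\nu\{\gamma\ni 0:\ a<\diam\gamma\le b\}=\kappa\log(b/a)$, where
$0<\kappa<\infty$.
\item[(W3)] We have $\nu\{\gamma:\ \diam\gamma\ge 1,\ \d\gamma\cap\ol\disk\ne
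\varnothing\}<\infty$.
\end{enumerate}
Properties (W1) and (W2) follow from Theorem 1 and Proposition 3 of \cite{Werner}.
Property (W3) is called {\em thinness} \cite{NW}.
It holds because a Brownian path crossing $j$ successive dyadic annuli fails to
disconnect them with probability exponentially small in $j$.

By (W3) and scale invariance, almost no boundary $\d\gamma$ passes through a given
point. Also by (W3),
\begin{equation}
\label{e:thin}
\nu\{\gamma\ni 0:\ \diam\gamma\ge 1,\ B(0,\eta)\not\subset\gamma\}\to 0
\quad\text{as }\eta\to 0.
\end{equation}
Fix $R_0$ so large that the family
$$
\Gamma(z,r)=\{\gamma:\ B(z,r)\subset\gamma\subset B(z,R_0r)\}
$$
has positive measure $\kappa_0$.
This measure does not depend on $z$ or $r$.

\begin{lem}
\label{l:transport}
Let $\Gamma_1,\dots,\Gamma_m$ be measurable families of Jordan domains in $K$.
Suppose that a source of $\gamma$ is measurably assigned to every pair $(i,\gamma)$
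with $\gamma\in\Gamma_i$, and that no domain is assigned to more than $M$ pairs.
Then the assigned sources form a set of measure at least
$M^{-1}\sum_i\nu(\Gamma_i)$.
\end{lem}

\begin{proof}
Discard the domains, whose boundaries meet the orbit of $v$.
Then the inverse branch taking $\gamma$ to its source extends to a polygon
$\Omega\Supset\gamma$ with rational vertices.
There are countably many such polygons and branches.
Split each $\Gamma_i$ accordingly, and apply (W1) to every part.
\end{proof}

\subsection{Nice scales vs. bounded returns}
Call a small number $r>0$ a {\em nice scale} if every pullback $W$ of $B(0,2r)$ of
positive order satisfies
\begin{equation}
\label{e:nice}
W\subset B(0,r/10)\qquad\text{or}\qquad \diam W\le\tfrac 1{10}\dist(0,W).
\end{equation}
This is a one-scale version of the backward contraction property of
Rivera-Letelier \cite{RL}.
We say that $f$ has {\em bounded returns} if there is $C_0$ with the following
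property: for every sufficiently small $r>0$, there is $q\ge 1$ such that
$\f{q-1}$ is univalent on $B(v,r)$ and maps this disk into $B(0,C_0\sqrt r)$.
Such $q$ is called a {\em return time} for $r$.

\begin{prop}
\label{p:dichotomy}
Either there are arbitrarily small nice scales, or $f$ has bounded returns.
\end{prop}

\begin{proof}
By the Koebe theorems, there is an absolute constant $M>1$ such that every univalent
function on $B(0,2Mr)$ omitting $0$ takes $B(0,2r)$ to a set satisfying the second
condition in \eqref{e:nice}.

Suppose first that there is $\gamma\in\Gamma(0,2Mr)$ such that
$f^{-1}(\delta)\subset B(0,r/10)$ for all sources $\delta$ of $\gamma$.
We show by induction on the order $n$ of $W$ that \eqref{e:nice} holds.
Let $\gamma_0=\gamma,\gamma_1,\dots,\gamma_n\supset W$ be the corresponding chain of
pullbacks.
If none of $\gamma_0,\dots,\gamma_{n-1}$ contains $v$, then $\gamma_n$ is univalent
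and omits $0$, and we are done by the choice of $M$.
Otherwise, some $\gamma_j$ with $j<n$ is a source, so that
$\gamma_{j+1}\subset B(0,r/10)$.
Then $W$ lies either in $B(0,r/10)$ or in a pullback of $B(0,2r)$ of smaller positive
order.
Since \eqref{e:nice} is inherited by subsets, $r$ is a nice scale.

Thus, if there are no small nice scales, then, for all small $r$, every
$\gamma\in\Gamma(0,2Mr)$ has a source $\delta$ with $\diam\delta\ge cr^2$.
Assign to $\gamma$ such a source of least order.
This assignment is injective, because $\gamma$ is the first forward image of
$\delta$ containing $0$.
By Lemma \ref{l:transport}, the assigned sources have measure at least $\kappa_0$.
By \eqref{e:thin}, one of them contains $B(v,\eta r^2)$, where $\eta>0$ is
independent of $r$.
It is mapped univalently into $B(0,2MR_0r)$.
Therefore, $f$ has bounded returns.
\end{proof}

\subsection{Levels}
Let $s(n)$ be the largest $s\le 1/3$ such that $\f n$ is univalent on $B(v,s)$ and
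maps this disk into $K$.
Define the {\em level} of $n$ as $\ell(n)=-\log s(n)\ge 1$.
The level is non-decreasing, and it tends to infinity since $v\in J$.
As $K$ is bounded, we have
\begin{equation}
\label{e:bdd}
s(n)\,|(\f a)'(v)|\le C\qquad\text{for }a\le n.
\end{equation}

\begin{lem}
\label{l:levels}
Suppose that $f$ has bounded returns.
There is $\theta>0$ such that, for all $n\ge 1$,
\begin{enumerate}
\item[(a)] no point of $B(v,\theta s(n))$ returns to this disk at a time
between $1$ and $n$;
\item[(b)] $|v_a-v_b|\ge c\,s(n)\,|(\f a)'(v)|$ for all distinct $a,b\le n$;
\item[(c)] $\ell(2n)\le\ell(n)+C$; in particular, $\ell(n)\le C\log 2n$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Set $s=s(n)$, and let $1\le j\le n$.
The map $\f j$ is univalent on $B(v,s)$, hence it omits $v$ there.
By Koebe, $|\f j-v|$ varies by a bounded factor on $B(v,s/2)$.
If $\theta$ is small, a return at time $j$ would therefore force $\f j$ to map
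$B(v,s/2)$ into itself.
This is impossible since $v\in J$.

(b) Choose $C_1\ge 1$ so that $f(B(0,C_0\sqrt r))\subset B(v,C_1r)$ for small $r$.
Decreasing $\theta$, we may assume that all $r\le r_1=\theta s(n)/C_1$ have return
times.
Any such return time $q$ satisfies $v_q\in B(v,\theta s(n))$, hence $q>n$ by (a).
Let $q_1$ be a return time for $r_1$.
If $v_b\in\f a(B(v,r_1))$, then both $v_{q_1}$ and $v_{q_1+b-a}$ lie in
$B(v,\theta s(n))$, contrary to (a).
It remains to apply the Koebe 1/4-theorem.

(c) Let $q_2$ be a return time for $\eta^2r_1$, where $\eta$ is a small constant.
Suppose that $q_2=q_1$.
Then $\f{q_1-1}$ maps $B(v,r_1)$ into $B(0,C_0\sqrt{r_1})$, and $v$ into
$B(0,C_0\eta\sqrt{r_1})$.
By the Schwarz lemma, $\f{q_1}$ maps $B(v,\eta r_1)$ into $B(v,C\eta^2r_1)$, hence
into itself, which is impossible.
Thus $q_1\ne q_2$, and (a) gives $|q_1-q_2|>n$.
The larger of the two return times exceeds $2n$, and so $s(2n)\ge\eta^2r_1$.
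\end{proof}

\section{Disks inscribed in Fatou components}
The {\em generation} of a component $V$ of the basin of the cycle of $\infty$ is the
least $n$ such that $\f n(V)\subset\Ac$.
The map $\f n$ is univalent on $V$, because the components of $\Ac$ are simply
connected and no other Fatou component contains a critical point.
In this section, we prove the following estimate.

\begin{thm}
\label{t:inradius}
Suppose that $f$ has bounded returns.
If a component of generation $n\ge 1$ contains a disk of radius $\rho$, then
$$
\rho\le C\exp\bigl(-c\sqrt{\ell(n)}\,\bigr).
$$
\end{thm}

This can be viewed as a quantitative form of the absence of wandering domains
\cite{Sul}.
Like the recent proof of Sullivan's theorem by Ye \cite{Ye}, our argument rests on
the geometry of large finite subsets of the plane rather than on deformations.

\subsection{Finite sets in the plane}
For a point $w$ of a finite set $Q\subset\C$ with $|Q|\ge 2$, write $d(w)$ for the
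distance from $w$ to $Q-\{w\}$.
The next statement is the lemma of Benjamini and Schramm \cite{BS}.
We include a proof, since we need polynomial dependence on $h$.

\begin{lem}
\label{l:BS}
Let $h\ge 100$.
For all but $|Q|/100$ points $w\in Q$, the set $Q\cap B(w,hd(w))$ is covered by one
disk of radius $d(w)/h$ and at most $Ch^7$ points.
\end{lem}

\begin{proof}
Use the standard nine shifted systems of dyadic squares, so that every disk lies
in a square of comparable size from one of the systems.
Call a square {\em heavy} if it contains at least $m\ge 2$ points of $Q$, and
{\em branching} if it has at least two heavy children.
Minimal heavy squares of one system are disjoint.
Hence there are at most $9|Q|/m$ branching squares.

Given $w$, choose a square $S\supset B(w,hd(w))$ of side at most $Chd(w)$.
Subdivide it into at most $Ch^4$ equal dyadic squares of side at most $d(w)/h$.
If at most one of them is heavy, then $Q\cap S$ is covered by one disk of radius
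$d(w)/h$ and $Ch^4m$ points.
Otherwise, $S$ is at most $C\log h$ generations above a branching square.
There are at most $C|Q|m^{-1}\log h$ such squares $S$.
Each of them is chosen for at most $Ch^2$ points $w$, since these points are
separated by at least $1/(Ch)$ times the side of $S$.
It remains to take $m$ to be a large multiple of $h^3$.
\end{proof}

\subsection{Typical times}
Assume that $f$ has bounded returns.
Fix a component $V$ containing $B(z_0,\rho)$.
We may assume that its generation belongs to $(2N,4N]$, where $N$ is a power of 2.
Set
$$
z_t=\f t(z_0),\qquad D_t=|(\f t)'(z_0)|,\qquad
H=\max\{100\diam K/\rho,\ \ell(N)\}.
$$
Note that $H\ge 100$, so that constant factors can be absorbed into powers $H^C$.
For $t\le 2N$, the disks $B(z_t,\rho D_t/4)$ lie in distinct Fatou components.
Hence they are disjoint from each other and from the orbit of $v$.

Call a power of two $n$ {\em admissible} if $C_2H^2\le n\le N$, where $C_2$ is a
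large constant.
For admissible $n$ and $t\in(n/2,n]$, set
$$
Q_n=\{z_0,\dots,z_{2n}\}\cup\{v_0,\dots,v_{2n}\},\qquad
d_t=\dist(z_t,Q_n-\{z_t\}).
$$
The disks $B(z_t,d_t/2)$ are disjoint, so that $d_t\le Cn^{-1/2}$ for all but $n/8$
values of $t$.
Let $h$ be either $100$ or $H$.
A time $t\in(n/2,n]$ is called {\em $h$-typical} if $d_t\le Cn^{-1/2}$, and
the conclusion of Lemma \ref{l:BS} holds for $z_t\in Q_n$.
There are at least $n/4$ such times.
For each of them, $B(z_t,hd_t)\subset K$ by the choice of $C_2$.
The pullback of $B(z_t,d_t)$ containing $z_0$ is univalent, and therefore
\begin{equation}
\label{e:d}
\rho D_t/4\le d_t\le CD_t.
\end{equation}

For an $h$-typical time $t$, the pigeonhole principle gives a disk
$\Delta_t=B(z_t,R)$ with $hd_t/4\le R\le hd_t/2$, whose {\em collar}
$$
\{z:\ (1-h^{-C})R\le|z-z_t|\le R\}
$$
contains no points of $Q_n$.
Let $u=u(t)\ge 0$ be the least time such that the pullback of $\Delta_t$ of order
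$t-u$ containing $z_u$ is univalent.
Denote by $g_t$ the corresponding inverse branch.
If $u\ge 1$, then $g_t(\Delta_t)$ is a source.
In this case, $g_t(v_{t-u})=v$, and the point $v_{t-u}$ is surrounded by the collar.

\subsection{Close approaches}
We first show that the orbit of $z_0$ must come close to the critical value.

\begin{lem}
\label{l:approach}
For every admissible $n$, there is $u\le n$ such that
$$
|z_u-v|\le H^C\min\{D_u,\ s(n)\}.
$$
\end{lem}

\begin{proof}
Take $h=H$, and let $t$ be a typical time.
We have $u=u(t)\ge 1$, since otherwise $K$ would contain a disk of radius
$H\rho/64$, by \eqref{e:d} and the 1/4-theorem.
Inside the collar, the distortion of $g_t$ is at most $H^C$.
Set $e=d_tD_u/D_t\le CD_u$.
Then $|z_u-v|\le H^Ce$, and $g_t(\Delta_t)\supset B(v,H^{-C}e)$.
The inclusion implies that $s(t-u)\ge H^{-C}e$. Thus
\begin{equation}
\label{e:approach}
|z_u-v|\le H^C\min\{D_u,\ s(t-u)\}.
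\end{equation}

If $|z_{u(t)}-v|\le s(n)$ for some typical $t$, we are done.
Otherwise, all points $z_{u(t)}$ lie in at most $C\ell(n)\le CH$ dyadic annuli around
$v$.
By \eqref{e:approach}, the disjoint disks $B(z_u,\rho D_u/4)$ have radii at least
$H^{-C}|z_u-v|$.
Hence every annulus contains at most $H^C$ of these points, and $u(t)$ takes at
most $H^C$ values.
One of the values is taken at least $n/H^C$ times, so that $t-u(t)\ge n/H^C-1$ for
some typical $t$.
By Lemma \ref{l:levels}(c), we have $s(t-u(t))\le H^Cs(n)$ for this $t$.
\end{proof}

In the opposite direction, the orbit of $z_0$ cannot come too close to the critical
orbit too early.

\begin{lem}
\label{l:early}
Let $m\le N$, $\tau\le m$ and $a\le 2m$.
If $|z_\tau-v_a|\le H^{A}D_\tau$ with $A\ge 0$, then
$$
s(2m)\,|(\f a)'(v)|\le H^{A+C}D_\tau.
$$
\end{lem}

\begin{proof}
Suppose that a disk $\Delta=B(z_\tau,LD_\tau)$ lies in $K$ and contains $v_i$ for at
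most one index $i<\tau$.
We claim that $L\le C/\rho$.
The pullback $W$ of $\Delta$ containing $z_0$ has degree at most two.
If the pullback of $B(z_\tau,LD_\tau/4)$ is univalent, then $L\le C$.
Otherwise, $W$ has degree two, and the critical value $v_i$ satisfies
$\rho D_\tau/4\le|z_\tau-v_i|<LD_\tau/4$.
The function $\xi=\sqrt{\f\tau-v_i}$ is then univalent on $W$.
Its image contains the disk of radius $c\sqrt{LD_\tau}$ around $\xi(z_0)$, and
$$
|\xi'(z_0)|=\frac{D_\tau}{2\sqrt{|z_\tau-v_i|}}\le\sqrt{D_\tau/\rho}.
$$
Hence $W\subset K$ contains a disk of radius $c\sqrt{L\rho}$, which proves the claim.

Now let $L$ be a large multiple of $1/\rho$.
If $\Delta\not\subset K$, then $LD_\tau\ge r_0$, and the lemma follows from
\eqref{e:bdd}.
If $\Delta\subset K$, then $\Delta$ contains a point $v_b$ with $b<\tau$ and $b\ne a$.
We have $|v_a-v_b|\le H^{A+C}D_\tau$, and Lemma \ref{l:levels}(b) applies.
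\end{proof}

\subsection{Neighbors}
From now on, $h=100$.
For every admissible $n$, choose one typical time $t=t_n\in(n/2,n]$.
Define the {\em type} of $n$ as the pair $(b,u)$, where $u=u(t)$, and $b$ is the
integer power of 2 such that $b\le d_t/D_t<2b$.

\begin{lem}
\label{l:types}
There are at most $C\log H$ types.
\end{lem}

\begin{proof}
By \eqref{e:d}, there are at most $C\log H$ values of $b$.
Fix one of them.
We need to bound the number of values $u\ge 1$ by a constant.

Consider a loop that goes from $z_t$ along a radius of $\Delta_t$ to the middle
circle of the collar, once around this circle, and back.
Since $t$ is typical, the radius can be chosen so that the loop stays at distance at
least $cd_t$ from $Q_n-\{z_t\}$.
Lift this loop by $\f t$ to a path starting at $z_0$, and let $x$ be the endpoint.
The loop is covered by a chain of boundedly many disks, on whose doubles the inverse
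branches of $\f t$ are univalent.
By Koebe,
$$
|x-z_0|\le Cb,\qquad \f t\text{ is injective on }B(x,cb).
$$
The $g_t$-image of the loop is a loop in the disk $g_t(\Delta_t)$ that winds once
around $v$.
Therefore, $\f{u-1}(x)=-z_{u-1}$ and $\f u(x)=z_u$.

Let $t'$ and $x'$ be constructed in the same way for a type $(b,u')$ with $u'>u$.
Then $\f{u'-1}(x)=z_{u'-1}$, whereas $\f{u'-1}(x')=-z_{u'-1}$.
Hence $x\ne x'$.
On the other hand, $\f{t'}$ takes both points to $z_{t'}$, so that $|x-x'|\ge cb$.
There is only room for boundedly many such points in $B(z_0,Cb)$.
\end{proof}

\begin{prop}
\label{p:groups}
The admissible numbers can be divided into at most $C\log H$ groups so that the level
varies by at most $C\log H$ on every group.
\end{prop}

\begin{proof}
{\em Step 1: the groups.}
Consider the numbers $n$ of a given type $(b,u)$, and write $t=t_n$.
Choose a nearest neighbor $y_n\in Q_n-\{z_t\}$ of $z_t$, and set $w_n=g_t(y_n)$.
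Since $g_t$ is univalent on $B(z_t,25d_t)$, we have
$$
|w_n-z_u|\le CbD_u,\qquad g_t(B(z_t,2d_t))\supset B(w_n,cbD_u).
$$
Hence the numbers of this type can be divided into boundedly many groups so that
$w_m\in g_t(B(z_t,2d_t))$ whenever $m$ and $n$ are in the same group.
By Lemma \ref{l:types}, there are at most $C\log H$ groups in total.

{\em Step 2: an old neighbor stays close.}
Let $m$ be the least element of a group, and $n$ another element.
We need to prove that
\begin{equation}
\label{e:goal}
s(2m)\le H^Cs(n).
\end{equation}
We may assume that $n\ge 4m$.
Write $\tau=t_m$ and $t=t_n$, so that $u\le\tau\le m$ and $t>n/2$.
We have $\f{\tau-u}(w_m)=y_m$.
Apply the Koebe theorems to the univalent pullbacks of $\Delta_t$ along the orbit of
$z_0$.
Together with \eqref{e:d}, they give
\begin{gather}
\label{e:close}
|\f{j-\tau}(y_m)-z_j|\le CD_j\qquad\text{for }\tau\le j\le t,\\
\label{e:univ}
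\f{t-\tau}\text{ maps }B(y_m,c\rho D_\tau)\text{ univalently into }K.
\end{gather}
There are two possibilities for the point $y_m\in Q_m$.

{\em Case 1:} $y_m=v_a$, where $a\le 2m$.
By \eqref{e:close} with $j=\tau$ and Lemma \ref{l:early}, we have
$s(2m)|(\f a)'(v)|\le H^CD_\tau$.
Hence $\f a$ maps $B(v,H^{-C}s(2m))$ univalently into the disk from \eqref{e:univ}.
Thus $s(a+t-\tau)\ge H^{-C}s(2m)$.
Since $t-\tau\ge n/4$, Lemma \ref{l:levels}(c) yields \eqref{e:goal}.

{\em Case 2:} $y_m=z_{\tau+q}$, where $0<|q|\le 2m$.
Lemma \ref{l:approach} applied to $n/2$ gives $j\le n/2$ with
$|z_j-v|\le H^C\min\{D_j,s(n)\}$.
Since $|z_j-v|\ge\rho D_j/4$, we also have $D_j\le H^Cs(n)$.
If $j<\tau$, then Lemma \ref{l:early} with $a=0$ gives $s(2m)\le H^CD_j$, and
\eqref{e:goal} follows.
If $j\ge\tau$, then, by \eqref{e:close}, both $z_j$ and $z_{j+q}$ lie in
$B(v,H^Cs(n))$.
Now \eqref{e:goal} follows from Lemma \ref{l:levels}(a).
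\end{proof}

\begin{proof}[Proof of Theorem \ref{t:inradius}]
If a power of two $n\le N$ is not admissible, then $\ell(n)\le C\log H$.
By Proposition \ref{p:groups}, the numbers $\ell(1),\ell(2),\ell(4),\dots,\ell(N)$
are therefore covered by $C\log H$ intervals of length $C\log H$.
Consecutive numbers in this list differ by at most $C$.
Hence $\ell(N)\le C\log^2H$.
If $H=\ell(N)$, then $\ell(N)$ is bounded, and there is nothing to prove.
Otherwise, we obtain $\rho\le C\exp(-c\sqrt{\ell(N)})$.
Finally, $\ell(4N)\le\ell(N)+C$.
\end{proof}

\section{Diameters of Fatou components}
A Fatou component with a small inscribed disk may still be long.
In this section, we exclude this possibility.
We set $Y=\d\Ac$ and assume that $f$ is {\em expanding} on $Y$, i.e.
$|(\f n)'(y)|\ge c\mu^n$ for some $\mu>1$, all $y\in Y$ and all $n$.
In particular, $0\notin Y$.
Note that the critical orbit may still accumulate on $Y$.

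\subsection{Excursions along the boundary}
We now apply the loop measure for the second time.

\begin{lem}
\label{l:excursion}
Suppose that $v\notin Y$.
There are a neighborhood $\Nc$ of $Y$ and a number $r_*>0$ with the following
property.
If $v_n,\dots,v_{n+L}\in\Nc$, then, for some $i\in[0,L]$, some
$\gamma\in\Gamma(v_{n+i},r_*)$ has a source $\delta$ of order $j\in(i,n+i]$ such that
$$
v_{n+i-j}\in\delta,\qquad\diam\delta\le Ce^{-cL}.
$$
\end{lem}

\begin{proof}
By expansion, we can choose $\Nc$ and $r_*$ so small that the following holds.
For every orbit $x,\dots,\f p(x)$ in $\Nc$, the disk $B(\f p(x),R_0r_*)$ lies in $K$
and does not contain $J$, and its pullbacks along this orbit avoid $v$ and have
exponentially decreasing diameters.
Fix $p_0\ge 1$ such that those of order at least $p_0$ have diameter less than $r_*$.

Let $i\in[0,L]$ be a multiple of $p_0$, and $\gamma\in\Gamma(v_{n+i},r_*)$.
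Pull $\gamma$ back along $v_{n+i},v_{n+i-1},\dots,v_0$ until it first contains $v$.
We obtain a source $\delta$ of some order $j\in(i,n+i]$.
We claim that the same $\delta$ arises from boundedly many pairs $(i,\gamma)$.

There is $d_0$ such that, after $d_0$ or more iterations, every disk of radius $r_*$
centered in $J$ covers $J$.
Since $\gamma=\f j(\delta)$, the orders $j$ corresponding to a given $\delta$ differ
by less than $d_0$.
Now fix $\delta$ and $j$, hence also $\gamma$, and suppose that they arise from two
indices $i$ and $i+p$, where $p\ge p_0$.
Then $j>p$, and the pullback $\gamma_l=\f{j-l}(\delta)$ contains both $v_{n+i-l}$
and $v_{n+i+p-l}$.
The set $\gamma_p$ contains $v_{n+i}$ and has diameter less than $r_*$, so that
$\gamma_p\subset\gamma$.
Thus $\f{j-p}$ maps $\delta$ into $\gamma$.
Since $\delta$ meets $\gamma_{j-p}$ at $v_{n+i+p-j}$, it lies in $\gamma_{j-p}$.
Then $v\in\gamma_{j-p}$, contrary to the choice of $j$.
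This proves the claim.

By Lemma \ref{l:transport}, the sources obtained in this way have measure at least
$cL$.
They all contain $v$ and lie in $K$.
By (W2), one of them has diameter at most $Ce^{-cL}$.
\end{proof}

\subsection{Nice scales imply shrinking}
In the next proof, the construction of the disk $E$ follows \cite{RL}, and
its use is the usual one for a non-persistently recurrent critical point,
cf. \cite{Milnor-LC}.

\begin{prop}
\label{p:shrink}
Suppose that there are arbitrarily small nice scales, that $0$ is recurrent, and that
the orbit of $0$ accumulates on $Y$.
Then there is $\eps>0$ such that the pullbacks of $B(y,\eps)$ shrink for every
$y\in Y$.
\end{prop}

\begin{proof}
Fix a nice scale $r$ so small that $B(0,3r)$ lies in $K-Y$.
Set $B'=B(0,r/10)$.

{\em Step 1: a nice disk.}
Let $O_n$ be the component of $\bigcup_{j=0}^nf^{-j}(B(0,r))$ containing $0$.
We show by induction that $O_n\subset B(0,2r)$.
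The set $O_n$ is the union of $B(0,r)$ and those components $Z$ of
$\bigcup_{j=1}^nf^{-j}(B(0,r))$ that meet $B(0,r)$.
If $j\ge 1$ is the first time when $\f j(Z)$ meets $B(0,r)$, then
$\f j(Z)\subset O_{n-j}\subset B(0,2r)$.
By \eqref{e:nice}, we have $Z\subset B(0,2r)$, as required.

Set $O=\bigcup O_n$, and let $E\subset B(0,2r)$ be the topological disk obtained from
$O$ by filling in the bounded complementary components.
For $n\ge 1$, the connected set $\f n(\d E)$ is disjoint from $O$.
If it meets $E$, then it lies in $E$.
But then $\d E$ is contained in one pullback of $B(0,2r)$, which contradicts
\eqref{e:nice}, since $\d E$ surrounds $B(0,r)$.
Hence the orbit of $\d E$ never enters $E$.
It follows that, of two intersecting pullbacks of $E$, the one of higher order lies in
the other.
By \eqref{e:nice}, a pullback of $E$ of positive order containing $0$ lies in $B'$.

{\em Step 2: pullbacks of degree two.}
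The orbit of $0$ stays outside $E$ for arbitrarily long periods of time, and it always
returns.
Hence it visits univalent pullbacks $X\not\ni 0$ of $E$ of arbitrarily large order.
Let $m$ be the first time when $\f m(0)\in X$.
No pullback of $X$ of order less than $m$ contains $0$.
Pulling $X$ back to $0$, we obtain a pullback $F\ni 0$ of $E$ of degree two.
Its order $p$ can be made arbitrarily large.

{\em Step 3: the pullbacks of $B'$ shrink.}
Let $W'\subset W$ be pullbacks of $B'$ and $E$ of order $n>p$, and set
$W_i=\f i(W)$.
If $0\notin W_i$ for all $i\le n-p$, then $W$ has degree at most $2^p$.
Otherwise, there is a least $j\le n-p$ with $W_j\subset F$.
Let $l\in[j+p,n]$ be the least time such that $W_l\subset B'$ or $l=n$.
In either case, $\f l(W')\subset B'$.
For $i\le l$, let $E_i\supset W_i$ be the pullback of $E$ of order $l-i$.
If $j+p\le i<l$, then $0\notin E_i$, since otherwise $W_i\subset B'$.
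Next, $E_{j+p}\subset E$, hence $E_j\subset F$.
If $i<j$, then $0\notin E_i$, since otherwise $W_i\subset F$.
Thus $E_0$ has degree at most two, and order $l\ge p$.
By the shrinking lemma, $W'$ is small in both cases, provided that we first
choose $p$ large, and then $n$ large.

{\em Step 4: disks centered on $Y$.}
Since $0$ is recurrent and $0\notin Y$, we have $v\notin Y$.
Take $L$ so large that the source given by Lemma \ref{l:excursion} satisfies
$f^{-1}(\delta)\subset B'$.
Choose $\eps$ so that, for all $y\in Y$ and $i\le L$, the set $\f i(B(y,2\eps))$ lies
in $\Nc$ and has diameter less than $r_*$.
Consider a chain of pullbacks $W_0=B(y,2\eps),W_1,\dots,W_l$, and a pullback
$W'\subset W_l$ of $B(y,\eps)$.
If $W_l$ is univalent, then the shrinking lemma applies.

Otherwise, let $n<l$ be the least index with $v\in W_n$.
Then $v_n,\dots,v_{n+L}\in\Nc$.
Take $i$, $j$, $\gamma$, $\delta$ from Lemma \ref{l:excursion}, and set $q=j-i\le n$.
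The set $W_q$ contains $v_{n-q}\in\delta$, and $\f j(W_q)=\f i(W_0)\subset\gamma$.
Hence $W_q\subset\delta$ and $W_{q+1}\subset B'$.
If $l-q$ is large, then $W'$ is small by Step 3.
If $l-q$ is bounded and $l$ is large, then $\f{l-q}(W')$ is small by the shrinking
lemma, since $W_q$ is univalent.
Then $W'$ is small as well.
\end{proof}

\subsection{Fatou components form a null-set}
We can now combine the two alternatives of Proposition \ref{p:dichotomy}.

\begin{thm}
\label{t:null}
Let $f$ be a quadratic rational function with one periodic critical point and one
critical point in the Julia set.
Suppose that $f$ is expanding on the boundary of the immediate basin of the
super-attracting cycle.
Then all components of the basin of this cycle have locally connected boundaries,
and, for every $\eps>0$, only finitely many of them have diameter greater than $\eps$.
\end{thm}

\begin{proof}
Let $k$ be the period, $U$ a component of $\Ac$, and $\psi:\disk\to U$ the B\"ottcher
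map, so that $\f{kj}(\psi(w))=\psi(w^{2^j})$.
Differentiate this identity, where $2^j(1-|w|)$ is comparable to a small constant.
Since $f$ is expanding near $Y$, we obtain $|\psi'(w)|\le C(1-|w|)^{\alpha-1}$ near
the unit circle, for some $\alpha>0$.
In particular, $\psi$ extends continuously to $\ol\disk$.

Let $V$ be a component of generation $n\ge 1$ with $\f n(V)=U$, and
$\phi:\disk\to V$ the Riemann map such that $\f n\circ\phi=\psi$.
The cluster set of $\phi$ at any point of the circle is connected and finite.
Hence $\phi$ also extends continuously, and $\d V$ is locally connected.
Every generation contains finitely many components.
It remains to prove that $\diam V\to 0$ as $n\to\infty$.

Suppose that every point of $Y$ has a neighborhood, whose pullbacks shrink.
Divide the circle into finitely many arcs, whose $\psi$-images lie in such
neighborhoods.
The $\phi$-image of each arc lies in one pullback of order $n$.
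Therefore, $\diam V=\diam\d V\to 0$.
This argument applies if $0$ is not recurrent, by Ma\~n\'e's theorem.
It applies if the closure of the orbit of $0$ is disjoint from $Y$, by the shrinking
lemma.
It also applies under the assumptions of Proposition \ref{p:shrink}.
By Proposition \ref{p:dichotomy}, we may thus assume that $0$ is recurrent and $f$
has bounded returns.
In particular, no $v_j$ belongs to $Y$.

We claim that, for a suitable constant $A\ge 1$ and all large $n$,
\begin{equation}
\label{e:far}
\dist(v_j,Y)\ge\sigma_n:=e^{-A\ell(n)}\qquad\text{for all }j\le n.
\end{equation}
Indeed, let $v_j,\dots,v_{j+L}\in\Nc$, where $L\le n$.
Lemma \ref{l:excursion} gives a source $\delta$ of order at most $2n$ and of diameter
at most $Ce^{-cL}$, whose image contains a disk of radius $r_*$.
The first $2n$ iterates of $f$ have derivatives at most $C/s(2n)$ on
$B(v,s(2n)/2)$.
Hence $\diam\delta\ge cs(2n)$, and $L\le C\ell(n)$.
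For large $n$, this is less than $n$ by Lemma \ref{l:levels}(c).
Thus the orbit of $v_j$ leaves $\Nc$ within $C\ell(n)$ steps.
Since $Y$ is invariant and $f$ is Lipschitz near $Y$, we obtain \eqref{e:far}.

Define $t$ by $t^\alpha=\sigma_n^2$, and let $\rho$ be the radius of the largest disk
in $V$.
By the 1/4-theorem, $|\phi'(w)|\le 4\rho/(1-|w|)$.
Hence the $\phi$-image of $\{|w|\le 1-t\}$ has diameter at most
$8\rho\log(1/t)\le C\rho\,\ell(n)$.
Now let $|w|=1$, and let $I$ be the radial segment from $(1-t)w$ to $w$.
Then $\psi(I)\subset B(\psi(w),C\sigma_n^2)$.
By \eqref{e:far}, all inverse branches of $\f n$ are defined on
$B(\psi(w),\sigma_n)$, and they take values in $K$.
By the Schwarz lemma, $\diam\phi(I)\le C\sigma_n$.
Theorem \ref{t:inradius} now gives
$$
\diam V\le C\ell(n)\exp\bigl(-c\sqrt{\ell(n)}\,\bigr)+Ce^{-A\ell(n)},
$$
and the right-hand side tends to zero.
\end{proof}

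\section{Julia sets in parameter slices}
We now verify the expansion assumption of Theorem \ref{t:null} in the slices, and
deduce the main results.

\subsection{The regions $\Uc_k$}
Let $k\ge 2$.
Outside $\Bc$, every element $\lambda\in Per_k(0)$ has a unique representative
$f_\lambda$ such that $c_1=\infty$, $c_2=0$ and $f_\lambda(\infty)=1$.
This representative depends holomorphically on $\lambda$.
We write $\Ac_\lambda$ for the immediate basin of the cycle of $\infty$, and
$Y_\lambda$ for its boundary.

Recall that $\Uc_k$ consists of the components of $Per_k(0)-\ol\Bc$ containing
hyperbolic elements.
By \cite{McMullen}, every neighborhood of a point of the bifurcation locus contains a
copy of the Mandelbrot set.
Hence every component of $Per_k(0)-\ol\Bc$ that meets the bifurcation locus lies in
$\Uc_k$.
For the same reason, every such component contains functions with Cremer points, and
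infinitely renormalizable functions, whose small Julia sets are not locally
connected.

The holomorphic motion in the following proof is the one used in \cite{AY,T09,MT}.

\begin{prop}
\label{p:expand}
If $\lambda\in\Uc_k$, then $f_\lambda$ is expanding on $Y_\lambda$.
\end{prop}

\begin{proof}
The statement holds for hyperbolic elements.
Any two points in a component of $Per_k(0)-\ol\Bc$ are connected by a chain of
holomorphic disks.
Thus we may assume that $\lambda$ runs through one such disk, and that
$f_0=f_{\lambda_0}$ is expanding on $Y_0=Y_{\lambda_0}$.

Since $0\notin\Ac_\lambda$, the B\"ottcher coordinates define a holomorphic motion
$\iota_\lambda:\Ac_{\lambda_0}\to\Ac_\lambda$ commuting with the dynamics.
By the $\lambda$-lemma \cite{MSS}, it extends to a holomorphic motion of the closures,
and every $\iota_\lambda:Y_0\to Y_\lambda$ is a H\"older continuous conjugacy.
For $y\in Y_0$, the function $\lambda\mapsto\iota_\lambda(y)$ is a locally uniform
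limit of the nowhere vanishing functions $\lambda\mapsto\iota_\lambda(a)$,
$a\in\Ac_{\lambda_0}$.
It does not vanish at $\lambda_0$.
By the Hurwitz theorem, $0\notin Y_\lambda$ for all $\lambda$.

Fix $\lambda$ and a small $\eps>0$; in the rest of the proof, constants may depend on
them.
Let $y\in Y_0$ and $n\ge 1$.
Since $Y_0$ is a finite union of non-degenerate continua, there is $y'\in Y_0$ such
that the maximum of the distances $|f_0^{\circ j}(y)-f_0^{\circ j}(y')|$ over
$j\le n$ equals $\eps$.
By expansion, the $j$-th distance is at most $C\mu^{j-n}$, and the $n$-th is at least
$c$.
Let $x=\iota_\lambda(y)$ and $x'=\iota_\lambda(y')$, and set
$e_j=|f_\lambda^{\circ j}(x)-f_\lambda^{\circ j}(x')|$.
Then $e_j\le C\mu^{\alpha(j-n)}$ for some $\alpha>0$, and $e_n\ge c$.
The derivative of $f_\lambda$ is bounded away from zero on $Y_\lambda$, so that
$$
e_{j+1}\le|f_\lambda'(f_\lambda^{\circ j}(x))|\,e_j\,(1+Ce_j).
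$$
The sum of the $e_j$ is bounded.
Hence $|(f_\lambda^{\circ n})'(x)|\ge ce_n/e_0\ge c\mu^{\alpha n}$.
\end{proof}

\subsection{Local connectivity}
By a theorem of Whyburn \cite[Chapter VI]{Wh42}, a continuum in the sphere is locally
connected if and only if its complementary components have locally connected
boundaries and only finitely many of them exceed any given diameter.

\begin{thm}
\label{t:main}
Let $k\ge 2$, and let $f$ represent a point of $\Uc_k$; for example, any point of the
bifurcation locus of $Per_k(0)$ that is not on the boundary of a type B component.
If $f$ has no Siegel disks, then the Julia set of $f$ is locally connected.
\end{thm}

\begin{proof}
The Julia set of a quadratic rational function is connected unless both critical
orbits converge to the same fixed point \cite{Milnor}.
Hence $J$ is connected.
If $c_2\notin J$, then $f$ is geometrically finite, and the result is due to Tan and
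Yin \cite{TY}.

Suppose that $c_2\in J$.
Then $f$ has no attracting or parabolic cycles other than the cycle of $c_1$.
Quadratic rational functions have no Herman rings \cite{Shi}, and there are no
wandering domains \cite{Sul}.
Therefore, the Fatou set is the basin of the cycle of $c_1$.
By Proposition \ref{p:expand} and Theorem \ref{t:null}, both conditions of Whyburn
hold.
\end{proof}

\subsection{Sierpi\'nski carpets}
Call a component $\Lambda$ of $\Uc_k$ a {\em carpet region} if, for some
$\lambda\in\Lambda$, the $k$ components of $\Ac_\lambda$ are Jordan domains with
disjoint closures.
By holomorphic motion, the same then holds for all $\lambda\in\Lambda$.
For example, the hyperbolic function of Milnor and Tan Lei
\cite[Appendix F]{Milnor} lies in a carpet region of $Per_3(0)$.

\begin{cor}
\label{c:carpet}
Let $f$ represent a point of a carpet region.
Suppose that $f$ has no Siegel disks, and that $c_2$ does not belong to the closure of
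any Fatou component.
Then the Julia set of $f$ is homeomorphic to the Sierpi\'nski carpet.
\end{cor}

\begin{proof}
The set $\ol\Ac$ is a disjoint union of closed Jordan disks, and its boundary contains
no critical values of the iterates of $f$.
Hence every iterated preimage of $\ol\Ac$ is a compact surface with boundary.
The components of its interior are simply connected Fatou components.
Thus all Fatou components are Jordan domains with disjoint closures.
The Julia set is a nowhere dense continuum, and it is locally connected by
Theorem \ref{t:main}.
These properties characterize the Sierpi\'nski carpet \cite{Wh58}.
\end{proof}

Theorem \ref{t:main} leaves two cases in the bifurcation locus open.
If a function from $\Uc_k$ has a Siegel disk, then Theorem \ref{t:null} still applies.
Therefore, local connectivity can only fail because of the Siegel disks and their
preimages, about which our proof says nothing.
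On $\d\Bc$, the function need not be expanding on the boundary of the immediate basin,
and Section 4 does not apply.
This suggests the following question: {\em is the Julia set locally connected for every
function on the boundary of a type B component?}

\end{document}
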